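\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem*{Rmk}{Remark}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CR}{\mathcal R}
\newcommand{\CV}{\mathcal V}
\newcommand{\CX}{\mathcal X}
\newcommand{\bC}{\mathbf C}
\newcommand{\bM}{\mathbf M}
\newcommand{\fb}{\mathfrak b}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

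\title{\bf The terminal motion of a rigid body falling in a Navier--Stokes liquid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether a rigid body that falls freely through a viscous incompressible liquid filling $\R^3$ attains a steady fall. For small effective weight, we prove that every weak solution does so, whatever its initial energy, for two classes of bodies. The first is defined by an open condition on the Stokes mobility and requires no symmetry. The second consists of the fore-and-aft symmetric bodies of revolution with nonzero inertial torque. For an arbitrary body, every linearly attracting Stokes fall persists and is attained from rest. The proof glues a quasi-steady interior flow to a solution in the whole space, and controls the error by a local decay estimate.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Model}
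A rigid body $\CB$, the closure of a smooth bounded domain with connected complement $\Omega=\R^3\setminus\CB$, moves under gravity in a liquid of unit density and viscosity. The density $\rho$ equals $1$ in $\Omega$ and lies between two positive constants in $\CB$. We assume $\int_\CB(\rho-1)\,dx\neq0$ and choose the origin and the unit of length so that
\[
\int_\CB(\rho-1)\,x\,dx=0,\qquad \CB\subset B_1=\{|x|<1\}.
\]
Weight and buoyancy then add up to one force $\ep g$ applied at the origin. Here $\ep>0$ is the dimensionless effective weight and $g\in S^2$. In a frame attached to the body, the motion is governed by
\begin{equation}\label{eq:sys}
\left\{\begin{aligned}
&\pd_tu+(u-r)\cdot\nabla u+\omega\times u=\Delta u-\nabla p,\quad \dv u=0
&&\text{in }\Omega\times\R_+,\\
&u=r=\xi(t)+\omega(t)\times x&&\text{in }\CB\times\R_+,\\
&\int_\CB\rho\,(\pd_tr+\omega\times r)\cdot\tilde r\,dx
=\ep g\cdot\tilde\xi-\int_{\pd\Omega}\mathbf T\mathbf n\cdot\tilde r\,dS
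&&\text{for all }\tilde r=\tilde\xi+\tilde\omega\times x,\\
&g'=g\times\omega,\qquad (u,g)|_{t=0}=(u_0,g_0).
\end{aligned}\right.
\end{equation}
The stress is $\mathbf T=\nabla u+(\nabla u)^\top-p\mathbf I$, and the normal $\mathbf n$ points into $\CB$. A time-independent solution is called a \emph{steady fall}. For an observer at rest it is a uniform translation or a screw motion about a vertical axis.

\medskip
Steady falls were constructed by Weinberger \cite{We73} and Serre \cite{Se}, and \cite{Se} also provides global weak solutions of \eqref{eq:sys}. Whether these solutions tend to a steady fall, and to which one, is the attainability problem of the theory of sedimentation; see the survey of Galdi \cite{Ga02}. The terminal orientation has been analysed under the quasi-steady hypothesis, which replaces the liquid by a steady flow at each instant. We refer to \cite{We72,GGM} for Stokes flow, and to \cite{Cox,GV,DMS} for the effect of weak inertia on symmetric bodies.

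For the evolution equations, the known long time results are of three kinds. If the translation of the body is \emph{prescribed}, the steady flow is attained \cite{GHS,HM,Pa}. If the body is free but feels no persistent force, it comes to rest for small data \cite{EMT,MT,Ga23}; see \cite{HJ,MP} for recent related work. If the body is a \emph{ball}, so that its orientation plays no role, Hishida \cite{Hi} proved that small nontrivial motions are stable under small disturbances. To our knowledge, convergence to a steady fall has not been proved for any nonspherical body, even for small data.

\subsection{Main result}
Let $\CD$ be the space of solenoidal fields in $C_0^\infty(\R^3)^3$ that are rigid near $\CB$. It is dense in the spaces
\begin{align*}
\CH&=\{\varphi\in L_2:\dv\varphi=0,\ \varphi\text{ is rigid in }\CB\},\\
\CV&=\{\varphi\in L_6:\nabla\varphi\in L_2,\ \dv\varphi=0,\ \varphi\text{ is rigid in }\CB\};
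\end{align*}
see \cite{Se,Ga02}. We write $r_\varphi=\xi_\varphi+\omega_\varphi\times x$ for the rigid field that agrees with $\varphi$ in $\CB$. With $(\cdot,\cdot)$ the inner product of $L_2(\R^3)$, set $\|\varphi\|_\rho^2=(\rho\varphi,\varphi)$ and
\[
\fb(u;w,\varphi)=\int_{\R^3}\rho\,\big((u-r_u)\cdot\nabla w+\omega_u\times w\big)\cdot\varphi\,dx .
\]
A \emph{weak solution} is a pair $(u,g)$, with $u\in C_w([0,\infty);\CH)\cap L_{2,\rm loc}([0,\infty);\CV)$ and $g'=g\times\omega_u$, such that
\begin{gather}
\frac{d}{dt}(\rho u,\varphi)+(\nabla u,\nabla\varphi)+\fb(u;u,\varphi)=\ep g\cdot\xi_\varphi
\qquad(\varphi\in\CD),\label{eq:weak}\\
\frac12\|u(T)\|_\rho^2+\int_0^T\|\nabla u\|_2^2\,dt\le\frac12\|u_0\|_\rho^2+\ep\int_0^Tg\cdot\xi_u\,dt
\qquad(T\ge0).\label{eq:energy}
\end{gather}
By \cite{Se}, one exists for every $(u_0,g_0)\in\CH\times S^2$.

For $g,b\in\R^3$, define the Stokes flows $\Phi_g,\Psi_b\in\CV$ driven by a force and by a torque:
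\begin{equation}\label{eq:stokes}
(\nabla\Phi_g,\nabla\varphi)=g\cdot\xi_\varphi,\qquad
(\nabla\Psi_b,\nabla\varphi)=b\cdot\omega_\varphi\qquad(\varphi\in\CV).
\end{equation}
Put $\bC g=\omega_{\Phi_g}$ and $\bM b=\omega_{\Psi_b}$. The matrix $\bM$ is symmetric and positive definite. In the slow time $\ep t$, the quasi-steady Stokes model is
\begin{equation}\label{eq:ode}
\dot g=X_0(g)=g\times\bC g\qquad\text{on }S^2 .
\end{equation}
We say that $u$ \emph{approaches} a family $U^*(t)\in\CV$ if, for every ball $B$,
\begin{equation}\label{eq:conv}
\begin{gathered}
\int_0^\infty\|u(t)-U^*(t)\|_{H^1(B)}^2\,dt<\infty,\qquad
u(t)-U^*(t)\rightharpoonup0\ \text{ in }L_2(B),\\
\xi_{u(t)}-\xi_{U^*(t)}\to0,\qquad \omega_{u(t)}-\omega_{U^*(t)}\to0\qquad(t\to\infty).
\end{gathered}
\end{equation}

\begin{thm}[global attainability]\label{thm:A}
Assume that $\bC$ has a nonreal eigenvalue. There is $\ep_0=\ep_0(\CB,\rho)>0$ such that for $0<\ep\le\ep_0$ there are two steady falls $(U_\pm,g_\pm)$ with the following property. For every weak solution, with initial data of any size, there is a sign for which $g(t)\to g_\pm$ and $u$ approaches $U_\pm$.
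\end{thm}

\begin{thm}[arbitrary bodies]\label{thm:B}
Let $g^0$ be a zero of $X_0$ at which both eigenvalues of the linearization have negative real part. For small $\ep$ there is a steady fall $(U^\ep,g^\ep)$, with $g^\ep\to g^0$ as $\ep\to0$, such that the following holds. For each compact subset $S$ of the basin of $g^0$ there are $c_*,\ep_0>0$ such that, if
\[
\ep\le\ep_0,\qquad g_0\in S,\qquad \|u_0\|_\rho^2\le c_*\ep,
\]
then for every weak solution $g(t)\to g^\ep$ and $u$ approaches $U^\ep$.
\end{thm}

We call the body \emph{symmetric} if $\CB$ and $\rho$ are invariant under all orthogonal maps that preserve the axis $\R e_3$. Homogeneous spheroids are examples. For such bodies $\bC=0$, and the orientation is decided by the inertial torque coefficient
\[
\gamma=\int_\Omega\big((\Phi-\xi_\Phi)\cdot\nabla\Psi_{e_2}\big)\cdot\Phi\,dx,\qquad \Phi=\Phi_{e_1+e_3}.
\]

\begin{thm}[symmetric bodies]\label{thm:C}
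Let the body be symmetric with $\gamma\ne0$. For $0<\ep\le\ep_0(\CB,\rho)$ there are flows $U_g\in\CV$ with $\omega_{U_g}=0$, depending continuously on $g\in S^2$ in $H^1_{\rm loc}$, such that $(U_g,g)$ is a steady fall when $g\cdot e_3\in\{0,\pm1\}$. Moreover:
\begin{enumerate}
\item For every weak solution, $u$ approaches $U_{g(t)}$, and $|g(t)\cdot e_3|$ tends to $0$ or to $1$.
\item For $0<s<1/2$ there are $c_*,\ep_1>0$ such that, if $\ep\le\ep_1$, $s\le|g_0\cdot e_3|\le1-s$ and $\|u_0\|_\rho^2\le c_*\ep^2$, the limit is $0$ when $\gamma<0$ and $1$ when $\gamma>0$.
\end{enumerate}
For a ball with radial density and small $\ep$, all the pairs $(U_g,g)$ are steady falls, and every weak solution approaches $U_{g(t)}$.
\end{thm}

\begin{Rmk}
We comment on the scope of these statements.
\begin{enumerate}
\item Suppose that forces applied at some point $x_h$ cause no rotation in Stokes flow. Such a point exists for all centrally symmetric shapes and all shapes of revolution. Then $\bC g=-\bM(x_h\times g)$, and $\bC$ is similar to an antisymmetric matrix. Hence Theorem \ref{thm:A} applies whenever $x_h\ne0$, for instance to every ellipsoid whose centre of mass is not its geometric centre. By perturbation, it applies to any shape when the line of action of $\ep g$ passes through a point far enough from the body, that is, when the origin is far from $\CB$ relative to its diameter. This occurs for nearly neutrally buoyant bodies with a given nonzero offset between the centre of mass and the centroid.
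\item Theorems \ref{thm:B} and \ref{thm:C} include the release from rest. For spheroids, the computations in \cite{Cox,GV,DMS} give $\gamma<0$ in the prolate case and $\gamma>0$ in the oblate case. With these signs, which we do not rederive, Theorem \ref{thm:C} says that the body turns broadside-on.
\item We prove no rate of convergence and we do not treat large $\ep$. Nonsymmetric bodies for which $\bC$ has only real eigenvalues are covered by Theorem \ref{thm:B} alone. In that case \eqref{eq:ode} may have periodic orbits.
\end{enumerate}
\end{Rmk}

The direct energy method fails for \eqref{eq:sys}. A steady fall $U$ has a wake of infinite energy, and the equation for $u-U$ contains $(r_u-r_U)\cdot\nabla U$, which the dissipation does not control. We use instead the \emph{local energy approach}, which goes back to Iwashita \cite{Iw}, in the form given by Shibata and Zhang \cite{SZ} for a compressible free boundary problem. Three devices are borrowed from \cite{SZ}.
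\begin{itemize}
\item A stationary interior solution is glued to a solution in the whole space. The error is then compactly supported, and only local decay is needed.
\item The coordinates are frozen at the final time. Here this means that the past of the body is compared with the steady motion through its \emph{present} position.
\item A rigid component is split off near the obstacle. The response of the far field to a rotation of the body is not small, but its large part is a uniform stream, which carries the body along without turning it.
\end{itemize}
Our parametrix is nonlinear and is built in the time domain along the unknown trajectory. We switch off its far field source at the times when the body is not falling regularly. This makes the error linear in the dissipation, and it is the reason why the initial data may be large.

Section \ref{sec:whole} treats the problem in $\R^3$, and Section \ref{sec:steady} the steady problems. The parametrix is constructed in Section \ref{sec:para}, and the theorems are proved in Section \ref{sec:proof}. Appendix \ref{sec:app} derives the relative energy inequality.

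\subsection*{Notation}
We write $\|\cdot\|_p$ for the norm of $L_p(\R^3)$, $\PP$ for the Leray projection in $\R^3$, and $\langle V\rangle$ for the mean of $V$ over $B_2$. For $r=\xi+\omega\times x$ we put
\[
|r|=|\xi|+|\omega|,\qquad \CX_r\varphi=r\cdot\nabla\varphi-\omega\times\varphi,\qquad
[V]=|V|+|\nabla V|+|\nabla^2V|.
\]
The norm of $\CV$ is $\|\nabla\varphi\|_2$, and it controls $|r_\varphi|$. We fix $c_0>0$ such that $g\cdot\xi_{\Phi_g}=\|\nabla\Phi_g\|_2^2\ge4c_0$ on $S^2$.

Let $\chi\in C_0^\infty(B_2)$ be radial and equal to $1$ near $\overline{B_1}$, and let $\mathbb B$ be the Bogovskii operator of $B_2\setminus\overline{B_1}$ \cite[Sec.~III.3]{Ga11}. For solenoidal $\varphi$ set $K_1\varphi=\chi\varphi-\mathbb B(\nabla\chi\cdot\varphi)$, and define $\chi_R$, $K_R$ by scaling. Then $K_R\varphi$ is solenoidal, equals $\varphi$ in $B_R$ and vanishes outside $B_{2R}$. We also put $\CK V=K_1(V-\langle V\rangle)$, so that $V-\CK V=\langle V\rangle$ in $\CB$.

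Constants $c,C$ do not depend on $\ep$, $R$ or the solution. Constants $C_R$ may depend on $R$. The symbol $o(1)$ refers to $\ep\to0$.

\section{Some model problem in $\R^3$}\label{sec:whole}
In this section we study the Navier--Stokes flow generated by a small localized force that moves downwards. Given a rigid motion $(Q(s),h(s))\in SO(3)\times\R^3$, put
\[
\varphi^\flat(s,x)=Q(s)\,\varphi\big(s,Q(s)^\top(x-h(s))\big).
\]
If $Q'=Q(\omega\times\cdot)$ and $h'=Q\xi$, then $\pd_s\varphi^\flat=(\pd_s\varphi-\CX_r\varphi)^\flat$.

The kernel of $\nabla^ke^{\tau\Delta}\PP$ is bounded by $C(\sqrt\tau+|x|)^{-3-k}$ \cite[Ch.~11]{LR}. Let $R\ge1$. For smooth $f$ supported in $\overline{B_{2R}}$, set $|f|_R=\max_{k\le4}R^{3+k}\|\nabla^kf\|_\infty$. By scaling,
\begin{equation}\label{eq:kernel}
|\nabla^ke^{\tau\Delta}\PP f(x)|\le C|f|_R\,(R+\sqrt\tau+|x|)^{-3-k}\qquad(k\le3).
\end{equation}

\begin{dfn}
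A \emph{source falling in the direction} $e\in S^2$ consists of a measurable set $\CG\subset\R$, a rigid motion $(Q,h)$, and forces $f(s)$ as above, such that $|f(s)|_R\le C\ep$, $f(s)=0$ for $s\notin\CG$, and
\begin{equation}\label{eq:fall}
e\cdot\big(h(s)-h(s')\big)\ge c_0\ep(s-s')-1\qquad(s'<s,\ \ s,s'\in\CG).
\end{equation}
\end{dfn}

To such a source we associate the equation
\begin{equation}\label{eq:mild}
V(t)=\int_{-\infty}^te^{(t-s)\Delta}\PP\big(f^\flat-\dv(V\otimes V)\big)(s)\,ds
\end{equation}
and the majorant
\[
H(t,x)=\ep\int_{\CG\cap(-\infty,t)}\big(R+\sqrt{t-s}+|x-h(s)|\big)^{-3}\,ds .
\]

\subsection{Solvability}
\begin{lem}\label{lem:H}
Under \eqref{eq:fall}, we have $\|H(t)\|_\infty\le C\ep/R$ and $\|H(t)\|_{5/2}\le C\ep^{3/5}$.
\end{lem}
\begin{proof}
The first bound is immediate. For $T=1,2,4,\dots$, let $H_T$ be the part of $H$ with $T\le1+t-s<2T$. Minkowski's inequality gives $\|H_T\|_{3/2}\le C\ep T^{1/2}$. By \eqref{eq:fall}, the times $s\in\CG$ at which $e\cdot h(s)$ lies in a given unit interval have measure at most $C/\ep$. Hence
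\[
\|H_T\|_\infty\le C\sum_{j\in\mathbb Z}(\sqrt T+|j|)^{-3}\le C/T .
\]
Thus $\|H_T\|_{5/2}\le C\ep^{3/5}T^{-1/10}$, and we sum over $T$.
\end{proof}

For $X=(t,x)$ put $|X|_*=|t|^{1/2}+|x|$. For nonnegative functions $\alpha,\beta$ on $\R^4$ define
\[
J_\alpha\beta(X)=\int_{\R^4}\frac{\alpha(Y)\beta(Y)}{|X-Y|_*^4}\,dY,\qquad
\|\alpha\|_{\mathbb X}=\sup_t\big(\|\alpha(t)\|_{5/2}+\|\alpha(t)\|_6\big).
\]
A \emph{potential} is a superposition, with nonnegative weights, of the functions $(R+|X-Z|_*)^{-j}$, where $Z\in\R^4$ and $j\in\{3,4\}$. The next lemma is of the kind used for drifts in a Kato class; compare Zhang \cite{Zh}.

\begin{lem}\label{lem:J}
For $p\in\{5/2,\infty\}$ and every potential $G$,
\begin{equation}\label{eq:J}
\sup_t\|J_\alpha\beta(t)\|_p\le C\|\alpha\|_{\mathbb X}\sup_t\|\beta(t)\|_p,\qquad
J_\alpha G\le C\|\alpha\|_{\mathbb X}\,G .
\end{equation}
If $\|\alpha\|_{\mathbb X}$ is small, $\beta$ is bounded and $\beta\le G+J_\alpha\beta$, then $\beta\le2G$.
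\end{lem}
\begin{proof}
The function $(\sqrt\tau+|x|)^{-4}$ has norm $C\tau^{-3/4}$ in $L_{6/5}$ and $C\tau^{-11/10}$ in $L_{5/3}$. We use the former for $\tau<1$ and the latter for $\tau>1$. The inequalities of H\"older and Young then give the first estimate.

For the second, put $l=R+|X-Z|_*$ and $l'=R+|Y-Z|_*$. If $l'<l/2$, then $|X-Y|_*\ge l/2>l'$. So in all cases
\[
|X-Y|_*^{-4}(l')^{-j}\le Cl^{-j}\big(|X-Y|_*^{-4}+|Y-Z|_*^{-4}\big),
\]
and we apply the first estimate with $\beta=1$. Finally, iteration gives $\beta\le\sum_{k<n}J_\alpha^kG+J_\alpha^n\beta$, and the last term tends to zero uniformly.
\end{proof}

\begin{prop}\label{prop:V}
For small $\ep$, equation \eqref{eq:mild} has a solution with $[V]\le CH$. It is the only solution that is small in $\mathbb X$.
\end{prop}
\begin{proof}
By \eqref{eq:kernel}, the linear term and its first two derivatives are bounded by $CH$. The quadratic term and its first two derivatives are bounded by $CJ_{[V]}[V]$. Lemmas \ref{lem:H} and \ref{lem:J} give a contraction in the norm $\sup_t(\|[V]\|_{5/2}+\|[V]\|_\infty)$ on a ball of radius $C\ep^{3/5}$. The last assertion of Lemma \ref{lem:J}, applied to the restriction of $[V]$ to times $\le t$, gives $[V(t)]\le CH(t)$. Uniqueness follows from \eqref{eq:J} with $p=5/2$.
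\end{proof}

\subsection{Local decay for the difference of two flows}
Put $\kappa(\tau)=(1+\tau)^{-1/2}(1+\ep^2\tau)^{-1}$, so that $\int_0^\infty\kappa^2\,d\tau\le C|\log\ep|$. The following estimate is the core of the paper.

\begin{thm}\label{thm:local}
Let $V,V_*$ be generated by two sources falling in the same direction. Suppose that $[t-\tau_0,t]\subset\CG\cap\CG_*$ and $h(t)=h_*(t)=0$. Suppose also that, for some $m\ge0$ and at each time $t-\tau$ with $0\le\tau\le\tau_0$,
\begin{equation}\label{eq:close}
|Q-Q_*|+\ep^{-1}|f-f_*|_R\le m\tau,\qquad |h-h_*|\le m\tau(\ep^{-1/2}+\ep\tau).
\end{equation}
Put $w=V-V_*$ and $\mu=m+\ep\kappa(\tau_0)$. Then, at time $t$,
\begin{align}
[w](x)&\le C(1+\ep|x|)\,\mu\qquad(x\in\R^3),\label{eq:w0}\\
\|\nabla w\|_{H^1(B_2)}+\|\PP\dv(V\otimes V-V_*\otimes V_*)\|_{L_2(B_2)}
&\le C\ep^{1/2}\mu+\frac{C\ep}{R^2+\tau_0}.\label{eq:w1}
\end{align}
\end{thm}
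\begin{proof}
Only times $\le t$ are considered. Let $w_{\rm lin}$ be the difference of the linear terms in \eqref{eq:mild}. Put $h_\theta=\theta h+(1-\theta)h_*$ and $\varrho_\theta=R+|X-(t-\tau,h_\theta(t-\tau))|_*$.

For $\tau\le\tau_0$ we pass from one source to the other in three moves. We replace $f$ by $f_*$, rotate $Q$ to $Q_*$ along a geodesic, and translate along $h_\theta$. The generator of a rotation, applied to $e^{\tau\Delta}\PP f_*$, preserves the bounds \eqref{eq:kernel} for $k\le2$. For $\tau>\tau_0$ we estimate the two sources separately. This gives $|\nabla^kw_{\rm lin}(X)|\le CG_k(X)$ for $k\le2$, where
\begin{align*}
G_k={}&\ep m\int_0^{\tau_0}\tau\Big(\varrho_1^{-3-k}+(\ep^{-1/2}+\ep\tau)\int_0^1\varrho_\theta^{-4-k}\,d\theta\Big)d\tau\\
&+\ep\int_{\tau_0}^\infty\big(1_{\CG}(t-\tau)\varrho_1^{-3-k}+1_{\CG_*}(t-\tau)\varrho_0^{-3-k}\big)\,d\tau .
\end{align*}
Note that $G_2\le G_1\le G_0$ and that $G_0$ is a potential. We have $[w-w_{\rm lin}]\le J_\alpha[w]$ with $\alpha=C([V]+[V_*])$. Lemma \ref{lem:J} therefore yields
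\begin{equation}\label{eq:wG}
[w]\le CG_0,\qquad [w-w_{\rm lin}]\le C\ep^{3/5}G_0 .
\end{equation}

Now take $X=(t,x)$ and $\lambda=1+\ep|x|$. By \eqref{eq:fall}, every point that occurs in $G_k$ satisfies $-e\cdot h_\theta(t-\tau)\ge c_0\ep\tau-1$. Hence $\varrho_\theta\ge c\varrho$, where $\varrho=(1+\tau)^{1/2}$ for $\tau\le C\lambda\ep^{-2}$ and $\varrho=\ep\tau$ for larger $\tau$. Integrating over these two ranges, we find
\begin{gather*}
\int_0^\infty\big(\ep\tau\varrho^{-3}+\ep^2\tau^2\varrho^{-4}+\ep\tau^2\varrho^{-5}+\tau\varrho^{-5}\big)\,d\tau\le C\lambda,\\
\int_0^\infty\tau\varrho^{-4}\,d\tau\le C\log\frac{\lambda}{\ep},\qquad
\int_{\tau_0}^\infty\varrho^{-3}\,d\tau\le C\lambda\kappa(\tau_0).
\end{gather*}
Thus $G_0\le C\lambda\mu$, which is \eqref{eq:w0}. Using $\varrho_\theta\ge R+\sqrt\tau$ for $\tau>\tau_0$, we also get
\[
G_1\le C\ep^{1/2}m+C\ep(R^2+\tau_0)^{-1}\qquad(|x|\le2).
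\]
With \eqref{eq:wG}, this bounds the first term in \eqref{eq:w1}. For $F=V\otimes w+w\otimes V_*$, \eqref{eq:w0} and Lemma \ref{lem:H} give
\[
\|\PP\dv F\|_{L_2(B_2)}\le C\|F\|_{H^1(B_4)}+C\int_{|x|>3}|x|^{-4}|F|\,dx\le C\ep^{3/5}\mu .\qedhere
\]
\end{proof}

\section{The steady problems}\label{sec:steady}
This section provides the steady flows with which a weak solution will be compared. They solve
\begin{equation}\label{eq:steady}
(\nabla U,\nabla\varphi)+\fb(U;U,\varphi)=\ep g\cdot\xi_\varphi-\ell\cdot\omega_\varphi\quad(\varphi\in\CD),
\qquad g\times\omega_U=0,
\end{equation}
where $-\ell$ is an external torque, and they satisfy
\begin{equation}\label{eq:steadybd}
\|\nabla(U-\ep\Phi_g)\|_2=o(1)\,\ep,\qquad \|U\|_{5/2}\le\ep^{1/2}.
\end{equation}
Steady falls correspond to $\ell=0$. The fields \eqref{eq:stokes} solve the Stokes system in $\R^3$ with compactly supported forces, and the force of $\Psi_b$ has zero mean. So for $|x|\ge3$,
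\begin{equation}\label{eq:decay}
|\nabla^k\Phi_g|\le C_k|g||x|^{-1-k},\qquad |\nabla^k\Psi_b|\le C_k|b||x|^{-2-k}.
\end{equation}

\subsection{Steady falls near a Stokes fall}
\begin{prop}\label{prop:fall}
Let $g^0$ be a nondegenerate zero of $X_0$. For small $\ep$ there is a steady fall $(U,g)$ that satisfies \eqref{eq:steadybd} and $|g-g^0|=o(1)$.
\end{prop}
\begin{proof}
Let $\pi$ be the projection onto the plane $(g^0)^\perp$, and let $\mathbf L$ be the linearization of $X_0$ on this plane. For $z\perp g^0$ put $g(z)=(g^0+z)/|g^0+z|$. Fix a small $\theta>0$, let $C_0=1+\sup_{|g|=1}\|\nabla\Phi_g\|_2$, and define
\[
\Sigma=\big\{(U,z):U\in\CV,\ \|\nabla(U-\ep\Phi_{g^0})\|_2\le C_0\theta\ep,\ \|U\|_{5/2}\le\ep^{1/2},\ |z|\le\theta\big\}.
\]
This set is convex, and it is compact and metrizable in the weak topology. For small $\ep$ it contains a truncation of $(\ep\Phi_{g^0},0)$.

Given $(\tilde U,\tilde z)\in\Sigma$, put $\tilde g=g(\tilde z)$ and $\hat r=\xi_{\tilde U}+(\omega_{\tilde U}\cdot\tilde g)\,\tilde g\times x$. We assign to $(\tilde U,\tilde z)$ the set of all $(U,z)\in\Sigma$ such that
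\begin{gather}
(\nabla U,\nabla\varphi)-(\CX_{\hat r}U,\varphi)=\ep\tilde g\cdot\xi_\varphi+(\tilde U\otimes\tilde U,\nabla\varphi)
-\big((\rho-1)\,\omega_{\tilde U}\times\tilde U,\varphi\big)\quad(\varphi\in\CD),\label{eq:lin}\\
z=\tilde z-\ep^{-1}\mathbf L^{-1}\pi(\tilde g\times\omega_U).\nonumber
\end{gather}
These sets are convex, and the graph is closed by Rellich's theorem. We check that they are nonempty.

By interpolation, $\|\tilde U\|_4^2\le C\ep^{23/14}$. Since $(\CX_{\hat r}\varphi,\varphi)=0$ on $\CD$, the Galerkin method gives a solution $U\in\CV$ of \eqref{eq:lin} with
\[
\|\nabla U\|_2^2\le\ep\tilde g\cdot\xi_U+C\ep^{23/14}\|\nabla U\|_2 .
\]
Along any sequence of data with $\ep\to0$, \eqref{eq:lin} shows that $U/\ep-\Phi_{\tilde g}\rightharpoonup0$ in $\CV$. The last inequality makes this convergence strong. Hence, for small $\ep$, $U$ satisfies the first condition in $\Sigma$, and $|z|\le C\theta^2+o(1)\le\theta$.

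It remains to bound $\|U\|_{5/2}$. On solenoidal test fields, the functional
\[
\langle f,\varphi\rangle=(\nabla U,\nabla\varphi)-(\CX_{\hat r}U,\varphi)-(\tilde U\otimes\tilde U,\nabla\varphi)
\]
satisfies $\langle f,\varphi\rangle=\langle f,K_1\varphi\rangle$. So it extends to a distribution supported in $\overline{B_2}$ with $\|f\|_{H^{-1}}\le C\ep$. Let $(Q,h)$ be the screw motion generated by $\hat r$. Its axis is parallel to $\tilde g$, so $\tilde g\cdot h'=\tilde g\cdot\xi_{\tilde U}\ge c_0\ep$. The field $U^\flat$ solves the nonstationary Stokes system in $\R^3$ and is bounded in $L_6$. Duhamel's formula from time $-\infty$ gives
\[
U^\flat(0)=\int_0^\infty e^{\tau\Delta}\PP\big(f-\dv(\tilde U\otimes\tilde U)\big)^\flat(-\tau)\,d\tau .
\]
For $\tau<1$ we have $\|e^{\tau\Delta}\PP f\|_{5/2}\le C\ep\tau^{-13/20}$. The contribution of $f$ from $\tau>1$ is bounded by $CH$ with $R=1$. The quadratic term is $O(\ep)$ in $L_{5/2}$ by \eqref{eq:J}. Lemma \ref{lem:H} now gives $\|U\|_{5/2}\le C\ep^{3/5}\le\ep^{1/2}$.

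By the Kakutani--Fan theorem \cite{Fan}, a correspondence with closed graph and nonempty convex values on a compact convex set has a fixed point. At such a point $\pi(g\times\omega_U)=0$, so $g\times\omega_U=0$ and $\hat r=r_U$. Then \eqref{eq:lin} is \eqref{eq:steady} with $\ell=0$. Finally we let $\theta$ tend to zero slowly with $\ep$.
\end{proof}

\subsection{Translating flows past a symmetric body}
Let $\tn Z$ be the infimum of $\|\nabla Z_1\|_2+\|\nabla Z_2\|_{5/2}$ over all decompositions $Z=Z_1+Z_2$ with $Z_1\in L_6$ and $Z_2\in L_{15}$. This norm controls the local $H^1$ norms and the norm of $L_6+L_{15}$.

\begin{prop}\label{prop:sym}
Let the body be symmetric. For small $\ep$ and each $g\in S^2$, problem \eqref{eq:steady} has a solution $(U_g,\ell(g))$ with $\omega_{U_g}=0$. It satisfies \eqref{eq:steadybd} uniformly in $g$, and
\begin{gather}
\tn{U_g-U_{\tilde g}-\ep\Phi_{g-\tilde g}}\le C\ep^{3/2}|g-\tilde g|,\label{eq:lip}\\
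\bM\ell(g)=\ep^2\big(\gamma+o(1)\big)(g\cdot e_3)\,e_3\times g\qquad\text{uniformly in }g.\label{eq:torque}
\end{gather}
For a ball, $\ell=0$.
\end{prop}
\begin{proof}
{\bf Step 1.} Let $\CV_0=\{\varphi\in\CV:\omega_\varphi=0\}$. Since $\bC=0$, we have $\Phi_g\in\CV_0$. We repeat the proof of Proposition \ref{prop:fall} in $\CV_0$, with $g$ fixed and without the variable $z$. This gives $U_g$, and $\ell(g)$ is the Lagrange multiplier of the constraint $\omega_\varphi=0$.

\smallskip
{\bf Step 2.} Let $U,\tilde U\in\CV_0$ be any two solutions satisfying \eqref{eq:steadybd}, for the directions $g,\tilde g$. Their difference $Z$ solves
\[
-\Delta Z-\xi_U\cdot\nabla Z+\nabla q=f+\dv F\ \text{ in }\R^3,\qquad
F=\xi_Z\otimes\tilde U-U\otimes Z-Z\otimes\tilde U .
\]
As before, $f$ is supported in $\overline{B_2}$, and $\|f\|_{H^{-1}}\le C\tn Z$. Moreover $\langle f,\varphi\rangle=\ep(g-\tilde g)\cdot\xi_\varphi$ on $\CV_0$. By \eqref{eq:steadybd}, $\|F\|_{L_2+L_{5/2}}\le C\ep^{1/2}\tn Z$.

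For $1<q<3$, the Oseen system in $\R^3$ with force $\dv F$ has a solution whose gradient is bounded in $L_q$ by $C_q\|F\|_q$, uniformly in the velocity $\xi_U$ \cite[Sec.~VII.4]{Ga11}. Let $Z_0$ be the Stokes flow in $\R^3$ with force $f$. By Plancherel's theorem, the squared Dirichlet distance between $Z_0$ and the Oseen flow with force $f$ is at most
\[
C\int_{\R^3}\min\Big(1,\frac{|\xi_U|^2}{|k|^2}\Big)\frac{|\hat f(k)|^2}{|k|^2}\,dk\le C\ep\|f\|_{H^{-1}}^2 ,
\]
because $|\hat f(k)|\le C\|f\|_{H^{-1}}$ for $|k|\le1$. Solutions in $L_6+L_{15}$ are unique, so $\tn{Z-Z_0}\le C\ep^{1/2}\tn Z$.

The field $Z_0-\ep\Phi_{g-\tilde g}$ is orthogonal to $\CV_0$ in the Dirichlet inner product, and adding $K_1(Z-Z_0)$ to it gives an element of $\CV_0$. Its norm is therefore at most $C\tn{Z-Z_0}$. Hence $\tn{Z-\ep\Phi_{g-\tilde g}}\le C\ep^{1/2}\tn Z$, which implies \eqref{eq:lip}. With $g=\tilde g$ we obtain uniqueness. Consequently $U_g$ is equivariant under the symmetries of the body.

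\smallskip
{\bf Step 3.} By \eqref{eq:stokes}, $\bC=0$ implies $\xi_{\Psi_b}=0$. We test \eqref{eq:steady} with truncations of $\Psi_b$ and use \eqref{eq:decay} to get
\[
b\cdot\bM\ell(g)=\int_{\R^3}\big((U_g-\xi_{U_g})\cdot\nabla\Psi_b\big)\cdot U_g\,dx=:b\cdot\Theta(U_g).
\]
Since $\nabla\Psi_b\in L_q$ for $1<q\le2$, the quadratic map $\Theta$ is bounded in the norm $\tn\cdot$. By \eqref{eq:steadybd} and \eqref{eq:lip}, the map $g\mapsto\ep^{-2}\Theta(U_g)-\Theta(\Phi_g)$ has Lipschitz constant $o(1)$.

Both $\Theta(U_g)$ and $\Theta(\Phi_g)$ are pseudovectors, so they are normal to every mirror plane of the body that contains $g$. Thus they are parallel to $e_3\times g$, and they vanish when $g\cdot e_3\in\{0,\pm1\}$. For a ball they always vanish. As $\Theta(\Phi_g)$ is quadratic in $g$, it equals $\gamma(g\cdot e_3)\,e_3\times g$. The distance from $g$ to the set $\{g\cdot e_3\in\{0,\pm1\}\}$ is comparable to $|g\cdot e_3||e_3\times g|$, and \eqref{eq:torque} follows.
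\end{proof}

\subsection{The far field of a steady flow}
Let $U$ be one of the flows above, and let $R\ge4$. Normalize its pressure $p$ to have zero mean on $B_{2R}\setminus B_R$, and set
\begin{equation}\label{eq:Wf}
W=U-K_RU,\qquad f_U=-\Delta W-\CX_{r_U}W+W\cdot\nabla W+\nabla\big((1-\chi_R)p\big).
\end{equation}
Then $W=0$ in $B_R$, and $f_U$ is supported in $\overline{B_{2R}}$.

\begin{lem}\label{lem:far}
Let $\ep\le\ep_0(R)$. Then $|f_U|_R\le C\ep$, and in the symmetric case $|f_{U_g}-f_{U_{\tilde g}}|_R\le C\ep|g-\tilde g|$. The force $f_U$, carried by the screw motion generated by $r_U$ with $\CG=\R$, falls in every direction $e$ with $|e-g|\le c$. The flow it generates is $W^\flat$.
\end{lem}
\begin{proof}
By \eqref{eq:steadybd} and interior regularity for the Stokes system, $U/\ep-\Phi_g\to0$ in $C^\infty_{\rm loc}(\Omega)$, and the normalized pressures converge likewise. So $f_U/\ep$ differs by $o(1)$ in $C^4$ from
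\[
-\Delta(\Phi_g-K_R\Phi_g)+\nabla\big((1-\chi_R)p_{\Phi_g}\big).
\]
By \eqref{eq:decay} and scaling, this expression is bounded by $C|g|$ in the norm $|\cdot|_R$. In view of \eqref{eq:lip}, the same argument applies to $(U_g-U_{\tilde g})/(\ep|g-\tilde g|)$.

The screw motion fixes $g$, so $e\cdot h'\ge g\cdot\xi_U-C\ep|e-g|\ge c_0\ep$. Finally, $W^\flat$ satisfies \eqref{eq:mild} by Duhamel's formula, and $\|\,|W^\flat|\,\|_{\mathbb X}\le C\ep^{1/2}$. The uniqueness in Proposition \ref{prop:V} applies.
\end{proof}

\section{Construction of the parametrix}\label{sec:para}
We now associate an approximate solution to a given weak solution $(u,g)$, and we write $r=r_u=\xi+\omega\times x$. The radius $R$ is large, $\eta=R^{-1/2}$, and $\ep$ is small depending on $R$. In particular, each of the finitely many factors $C_R\,o(1)$ below is at most $\eta^2$. Two cases are treated together.

\smallskip\noindent
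{\bf Case I.} We are given finitely many nondegenerate zeros $g_i^0$ of $X_0$, with the steady falls $(U_i,g_i)$ of Proposition \ref{prop:fall}. Take cut-offs $\zeta_i\in C^\infty(S^2)$ with disjoint supports, equal to $1$ near $g_i^0$. Set
\[
\nu=1,\qquad d(g)=\min_i|g-g_i|,\qquad
N(g)=K_R\Big(\ep\Phi_g+\sum_i\zeta_i(g)(U_i-\ep\Phi_{g_i})\Big).
\]
{\bf Case II.} The body is symmetric. Set
\[
\nu=2,\qquad d(g)=|g\cdot e_3||e_3\times g|,\qquad N(g)=K_R\big(U_g+\Psi_{\ell(g)}\big),
\]
except that $d=0$ for the ball.

\smallskip
In both cases $N:S^2\to\CV\cap H^1$ has Lipschitz constant at most $C_R\ep$, and $\|N(g)-\ep K_R\Phi_g\|_{H^1}\le C_R\,o(1)\,\ep$. Moreover,
\begin{equation}\label{eq:N}
\|\nabla(N(g)-\ep\Phi_g)\|_2\le C\eta\ep,\qquad g\cdot\xi_{N(g)}\ge3c_0\ep,\qquad
|g\times\omega_{N(g)}|\le C\ep^\nu d(g).
\end{equation}

The parametrix has the form
\begin{equation}\label{eq:a}
a=V+n,\qquad n=N(g)+\ep y-\CK V,
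\end{equation}
where $y$ is an initial layer and $V$ is a flow in $\R^3$, written in the frame of the body. Both are defined below. The remainder is
\begin{equation}\label{eq:R}
\langle\CR,\varphi\rangle=\big(\rho(\pd_ta+(a-r)\cdot\nabla a+\omega\times a),\varphi\big)
+(\nabla a,\nabla\varphi)-\ep g\cdot\xi_\varphi .
\end{equation}
We measure it by the dissipation
\[
D(t)=\|\nabla v(t)\|_2+\ep^\nu d(g(t)),\qquad v=u-a .
\]

\begin{thm}\label{thm:rem}
For $R$ large and $\ep\le\ep_0(R)$, every weak solution satisfies
\begin{equation}\label{eq:rem}
\int_0^T\|\CR\|_{\CV'}^2\,dt\le C\eta^2\Big(\int_0^TD^2\,dt+\ep_T\Big)\qquad(T\ge0),
\end{equation}
where $\ep_T=\ep^2$ if $\ep T$ is an integer, and $\ep_T=\ep$ otherwise.
\end{thm}

\subsection{The initial layer}
\begin{lem}\label{lem:y}
There are $L=L(R)\ge R$ and $y\in C^1([0,\infty);\CV)$, supported in $B_{2L}$, such that $\|y(t)\|_{H^1}\le C_Re^{-t/C_R}$ and
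\[
\|y(0)+K_R\Phi_{g_0}\|_2+\|\CR_y\|_{L_2(\R_+;\CV')}\le C\eta,\qquad
\langle\CR_y,\varphi\rangle=(\rho\pd_ty,\varphi)+(\nabla y,\nabla\varphi).
\]
\end{lem}
\begin{proof}
By linearity it suffices to take $g_0=e_j$. Let $A$ be the self-adjoint operator in $(\CH,\|\cdot\|_\rho)$ defined by the Dirichlet form on $\CH\cap\CV$. It is nonnegative and injective. So there is $z_0$ with compact spectral support in $(0,\infty)$ and $\|z_0+K_R\Phi_{g_0}\|_\rho\le\eta$. Put $z=e^{-tA}z_0$. For every solenoidal $\varphi\in H^1$,
\[
|(z,\varphi)|\le|(z,K_1\varphi)|+|(\rho z,\varphi-K_1\varphi)|
\le C\big(\|z\|_\rho+\|A^{-1/2}z\|_\rho\big)\|\nabla\varphi\|_2 .
\]
Hence $Y=\curl(-\Delta)^{-1}z$ decays exponentially in $H^2$, and so does $\pd_tY$. Set $y=\curl(\chi_LY)$, which equals $z$ in $B_L$. Since $\CR_z=0$,
\[
\|\CR_y\|_{\CV'}\le C\|(1-\chi_L)\pd_tY\|_2+C\|(1-\chi_L)Y\|_{H^2}.
\]
The conclusion follows for large $L$ by dominated convergence.
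\end{proof}

From now on $\ep L\le1$. We put $D_1=D+\ep\|y\|_{H^1}$, so that $\int_0^TD_1^2\le2\int_0^TD^2+C_R\ep^2$.

\subsection{The exterior part}
Define $\delta(t)=|r-r_{N(g)}|+\ep^\nu d(g)$. This quantity is determined by the weak solution, and $|g'|\le C\delta$ by \eqref{eq:N}. Divide time into the blocks $I_k=[k/\ep,(k+1)/\ep)$, $k\ge0$. For a small constant $\sigma>0$, independent of $R$ and $\ep$, call $I_k$ \emph{good} if
\[
\text{the mean of $\delta^2$ over }I_j\cup\dots\cup I_k\text{ is at most }\sigma^2\ep^2
\qquad\text{for all }0\le j\le k .
\]
The other blocks are \emph{bad}. Let $\CG$ be the union of the good blocks. We call its connected components \emph{runs}.

On a good block, $\int\delta\le\sigma$. In Case I this gives $d(g)\le C\sigma$ throughout the block. So, for small $\sigma$, each run has one index $i$ with $|g-g_i|\le C\sigma$ and $\zeta_i(g)=1$. For $t\in\CG$ we define the \emph{frozen state}
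\[
(U^*,g^*,\ell^*)(t)=\begin{cases}(U_i,g_i,0)&\text{in Case I},\\
\big(U_{g(t)},g(t),\ell(g(t))\big)&\text{in Case II}.\end{cases}
\]
Let $r^*=\xi^*+\omega^*\times x$ be the rigid part of $U^*$, and $W^*=U^*-K_RU^*$. In both cases
\begin{equation}\label{eq:E}
N(g)=K_R(U^*+E),\qquad E=\ep\Phi_{g-g^*}+\Psi_{\ell^*},\qquad
\ep|g-g^*|+|\ell^*|\le C\ep^\nu d(g).
\end{equation}

Let $(Q,h)$ be the actual motion of the body. Then $e=Qg$ is constant. If $s\in\CG$ and $0\le s'<s$, goodness gives $\int_{s'}^s\delta\le\sigma\ep(s-s')+2\sigma$. By \eqref{eq:N},
\[
e\cdot(h(s)-h(s'))=\int_{s'}^sg\cdot\xi\,dt\ge(3c_0-\sigma)\ep(s-s')-2\sigma .
\]
Thus \eqref{eq:fall} holds if $\sigma\le\min(c_0,1/2)$. Set $f(t)=f_{U^*(t)}$ on $\CG$ and $f=0$ elsewhere. We define $V$ by requiring that $V^\flat$ be the flow generated by this falling source. Then $V(0)=0$, and
\begin{gather}
\pd_tV=\Delta V+\CX_rV+\PP\big(f-\dv(V\otimes V)\big),\label{eq:V}\\
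\|[V]\|_\infty\le C\ep/R,\qquad \|[V]\|_{5/2}\le C\ep^{3/5}.\label{eq:Vbd}
\end{gather}
These bounds hold however large $u$ is. On bounded time intervals, $[V^\flat]\le CH$ also shows that $[V]=O(|x|^{-3})$.

This completes the definition \eqref{eq:a}. The field $a$ is locally Lipschitz in time with values in $\CH$, and $(1+|x|)(|a|+|\nabla a|)$ is locally bounded in time in $L_2$. Furthermore,
\begin{equation}\label{eq:aprop}
\|a\|_3\le C\eta,\qquad \|a(0)\|_\rho\le C\eta\ep,\qquad
r=r_{N(g)}+\ep r_y+\langle V\rangle+r_v .
\end{equation}
The constant $\langle V\rangle$ does not contribute to $\omega$. Hence $|g'|\le CD_1$ and $|r|\le C(\ep+D_1)$.

\begin{lem}\label{lem:bad}
The number $\beta(T)$ of bad blocks contained in $[0,T]$ satisfies $\ep\beta(T)\le C\int_0^TD^2\,dt$.
\end{lem}
\begin{proof}
Starting from the last of these blocks and moving to the left, we cover them by disjoint windows $I_j\cup\dots\cup I_k$ on which the mean of $\delta^2$ exceeds $\sigma^2\ep^2$. By \eqref{eq:Vbd} and \eqref{eq:aprop}, $\delta\le C(D+\ep\|y\|_{H^1}+\ep/R)$. The mean of $\ep^2\|y\|_{H^1}^2$ over a window is at most $C_R\ep^3$. So, for $R$ large and $\ep$ small, the mean of $D^2$ over each window is at least $c\ep^2$. We sum over the windows.
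\end{proof}

\subsection{Proof of Theorem \ref{thm:rem}}
{\bf Step 1: the remainder is local.} Subtracting \eqref{eq:V} from \eqref{eq:R}, we obtain for $\varphi\in\CH\cap\CV$
\begin{equation}\label{eq:split}
\begin{aligned}
\langle\CR,\varphi\rangle={}&\big\{(\nabla N(g),\nabla\varphi)+(f,\varphi)-\ep g\cdot\xi_\varphi\big\}
+\langle\CQ(n,V,r),\varphi\rangle+\ep\langle\CR_y,\varphi\rangle\\
&-(\nabla\CK V,\nabla\varphi)+\big(\rho\,\pd_tN(g)-\rho\,\CK\pd_tV+(\rho-1)\pd_tV,\varphi\big),
\end{aligned}
\end{equation}
where, with $a=V+n$,
\[
\CQ(n,V,r)=\rho\,(a\cdot\nabla a-\CX_ra)-(V\cdot\nabla V-\CX_rV).
\]
The term $\CQ$ is supported in $\overline{B_{2L}}$. It is a bounded quadratic map from $H^1(B_{2L})\times H^1(B_{2L})\times\R^6$ to $\CV'$, and it has no term quadratic in $r$. Both $n$ and $V$ are bounded by $C_R\ep$ in $H^1(B_{2L})$. The second line of \eqref{eq:split} has norm at most
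\begin{equation}\label{eq:line2}
C\|\nabla V\|_{L_2(B_2)}+C\|\pd_tV\|_{L_2(B_2)}+C_R\ep D_1 .
\end{equation}

{\bf Step 2: a bound valid at all times.} We have $\|f\|_{6/5}+\|f\|_2\le C\eta\ep$. By \eqref{eq:stokes} and \eqref{eq:N}, the term in braces has norm at most $C\eta\ep$. Next, \eqref{eq:Vbd} gives $\|V\cdot\nabla V\|_2\le C\ep^{3/2}$, so \eqref{eq:V} yields
\[
\|\pd_tV\|_{L_2(B_2)}\le C\eta\ep+C\ep D_1 .
\]
Also $\|\CQ\|_{\CV'}\le C_R\ep(\ep+D_1)$. Altogether,
\begin{equation}\label{eq:crude}
\|\CR\|_{\CV'}\le C\eta\ep+C_R\ep D_1+\ep\|\CR_y\|_{\CV'} .
\end{equation}

{\bf Step 3: comparison with the frozen state.} Let $t$ lie in a run that starts at $t_0<t$. Put $\tau_0=t-t_0$, $w(t)=V(t)-W^*(t)$ and
\[
m(t)=\sup_{0<\tau\le\tau_0}\frac1\tau\int_{t-\tau}^t\big(|\omega-\omega^*|+\ep^{1/2}|\xi-\xi^*|\big)(s)\,ds,
\qquad \mu(t)=m(t)+\ep\kappa(\tau_0).
\]
Since $r$ is continuous, $|r-r^*|(t)\le\ep^{-1/2}m(t)$.

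We use the fixed frame that coincides with the frame of the body at time $t$. In it, $Q(t)=\mathbf I$, $h(t)=0$ and $e=g(t)$. Let $(Q_*,h_*)$ be the screw motion generated by $r^*(t)$ with the same position at time $t$, and let it carry the force $f_*=f(t)$. By Lemma \ref{lem:far}, for small $\sigma$ this source falls in the direction $e$, and its flow at time $t$ is $W^*(t)$.

From $(QQ_*^\top)'=Q((\omega-\omega^*)\times\cdot)Q_*^\top$ we get $|Q-Q_*|(t-\tau)\le m\tau$. In Case I, $f$ and $\xi^*$ are constant on the run. In Case II, $\omega^*=0$, so $|g(t-\tau)-g(t)|\le m\tau$. By \eqref{eq:lip} and Lemma \ref{lem:far}, in both cases
\[
|f(t-\tau)-f(t)|_R+|\xi^*(t-\tau)-\xi^*(t)|\le C\ep m\tau .
\]
Integrating $h'-h_*'=Q\xi-Q_*\xi^*(t)$, we obtain \eqref{eq:close} with $Cm$ in place of $m$. So \eqref{eq:w0} and \eqref{eq:w1} hold for $w(t)$.

Since $W^*=0$ in $B_2$, subtracting the equation of $W^*(t)$ from \eqref{eq:V} gives
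\[
\pd_tV=\Delta w+\CX_{r^*}w+\CX_{r-r^*}V-\PP\dv(V\otimes V-W^*\otimes W^*)\qquad\text{in }B_2 .
\]
Therefore \eqref{eq:line2} is at most $C\ep^{1/2}\mu+C\ep(R^2+\tau_0)^{-1}+C_R\ep D_1$.

By \eqref{eq:steady} and \eqref{eq:Wf}, with $\CQ^*=\CQ(K_RU^*,W^*,r^*)$,
\[
(\nabla K_RU^*,\nabla\varphi)+(f,\varphi)+\langle\CQ^*,\varphi\rangle=\ep g^*\cdot\xi_\varphi-\ell^*\cdot\omega_\varphi .
\]
By \eqref{eq:E} and \eqref{eq:stokes}, the first two terms of \eqref{eq:split} thus add up to
\[
(\nabla(K_RE-E),\nabla\varphi)+\langle\CQ-\CQ^*,\varphi\rangle .
\]
Here $\|\nabla(K_RE-E)\|_2\le C\eta D$ by \eqref{eq:decay}. Since $n-K_RU^*=K_RE+\ep y-\CK w$, we also have
\[
\|\CQ-\CQ^*\|_{\CV'}\le C_R\ep\big(D_1+\mu+|r-r^*|\big).
\]
Hence, on a run,
\begin{equation}\label{eq:fine}
\|\CR\|_{\CV'}\le C\eta D+C_R\ep^{1/2}(D_1+\mu)+\frac{C\ep}{R^2+t-t_0}+\ep\|\CR_y\|_{\CV'} .
\end{equation}

{\bf Step 4: summation.} On a run, $r-r^*=r_E+\ep r_y+r_v+\langle w\rangle$. Thus
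\[
|\omega-\omega^*|\le CD_1,\qquad |\xi-\xi^*|\le C(D_1+\mu).
\]
Let $I$ be a bounded initial segment of the run. The Hardy--Littlewood maximal theorem gives $\|m\|_{L_2(I)}\le C\|D_1\|_{L_2(I)}+C\ep^{1/2}\|\mu\|_{L_2(I)}$. These norms are finite, because $r$ is locally bounded. Absorbing the last term, we get
\begin{equation}\label{eq:mu}
\int_I\mu^2\,dt\le C\int_ID_1^2\,dt+C\ep^2|\log\ep| .
\end{equation}

The complete blocks in $[0,T]$ consist of $\beta(T)$ bad blocks and at most $\beta(T)+1$ initial segments of runs. We use \eqref{eq:crude} on the former, and \eqref{eq:fine}, \eqref{eq:mu} on the latter. The terms with $D$, $D_1$ and $\CR_y$ contribute at most $C\eta^2(\int_0^TD^2+\ep^2)$ in total. Apart from these, each bad block contributes at most $C\eta^2\ep$, and each run at most
\[
C\ep^2R^{-2}+C_R\ep^3|\log\ep|\le C\eta^2\ep^2 .
\]
If $\ep T$ is not an integer, \eqref{eq:crude} on the last incomplete block adds $C\eta^2\ep$. Lemma \ref{lem:bad} now gives \eqref{eq:rem}. \qed

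\section{Attainability of the steady falls}\label{sec:proof}
We first combine Theorem \ref{thm:rem} with a Lyapunov function for the orientation. We then choose this function for each of the main theorems.

\subsection{Local energy estimate}
Put $X_\ep(g)=\ep^{-\nu}g\times\omega_{N(g)}$. Suppose that $\Lambda_\ep\in C^1(S^2)$ and a set $S'\subset S^2$ satisfy
\begin{equation}\label{eq:lyap}
|\nabla\Lambda_\ep|\le Cd,\qquad \nabla\Lambda_\ep\cdot X_\ep\le-cd^2\qquad\text{on }S',
\end{equation}
where $\nabla$ is the gradient on the sphere.

\begin{prop}\label{prop:main}
There is $\vartheta>0$ such that the following holds for all large $R$ and all $\ep\le\ep_0(R)$. If $g(t)\in S'$ on $[0,T]$, then
\begin{equation}\label{eq:main}
\frac12\|v(T)\|_\rho^2+\vartheta\ep^\nu\Lambda_\ep(g(T))+c\int_0^TD^2\,dt
\le\|u_0\|_\rho^2+\vartheta\ep^\nu\Lambda_\ep(g_0)+C\eta^2(\ep^\nu+\ep_T).
\end{equation}
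If $g(t)\in S'$ for all $t$, then $d(g(t))\to0$, there is an unbounded run, and $u$ approaches the frozen state of this run.
\end{prop}
\begin{proof}
By Lemma \ref{lem:rel} in the appendix and \eqref{eq:aprop},
\[
\frac12\|v(T)\|_\rho^2+\frac12\int_0^T\|\nabla v\|_2^2\,dt
\le\|u_0\|_\rho^2+C\eta^2\ep^2+C\int_0^T\|\CR\|_{\CV'}^2\,dt .
\]
Since $g'=\ep^\nu X_\ep(g)+g\times(\omega_v+\ep\omega_y)$, \eqref{eq:lyap} gives
\[
\ep^\nu\frac d{dt}\Lambda_\ep(g)\le-c\,\ep^{2\nu}d(g)^2+C\|\nabla v\|_2^2+C\ep^{\nu+1}\|y\|_{H^1}.
\]
We integrate this inequality and add a small multiple $\vartheta$ of it to the previous one. Then we insert \eqref{eq:rem} and absorb $C\eta^2\int_0^TD^2$ by taking $R$ large. This proves \eqref{eq:main}.

Now let $g(t)\in S'$ for all $t$. Then $D\in L_2(\R_+)$ and $v$ is bounded in $\CH$. Hence $r$ is bounded, and $u$ is bounded in $L_{2,\rm loc}$. The function $d(g(t))$ is Lipschitz and square integrable, so it tends to zero. By Lemma \ref{lem:bad} there are finitely many bad blocks. So there is a run $[t_0,\infty)$, and $\mu\in L_2(t_0,\infty)$ by \eqref{eq:mu}. On this run
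\[
u-U^*=v+K_RE+\ep y+w-\CK w .
\]
With \eqref{eq:w0}, this proves that the integral in \eqref{eq:conv} is finite.

By \eqref{eq:V}, \eqref{eq:Vbd} and \eqref{eq:lip}, $w$ is Lipschitz in time with values in $L_2(B)$ for every ball $B$. Being square integrable, it tends to zero there. Hence $a-U^*\to0$ in $L_{2,\rm loc}$.

For $\varphi\in\CD$, we move all derivatives in \eqref{eq:weak} onto $\varphi$ and see that $(\rho u,\varphi)$ is Lipschitz. So $(\rho(u-U^*),\varphi)$ is Lipschitz and square integrable, and it tends to zero. Thus $(\rho v,\varphi)\to0$. As $\CD$ is dense in $\CH$ and $v$ is bounded, $v\rightharpoonup0$ in $\CH$. In particular $r_v\to0$, and the limits in \eqref{eq:conv} follow.
\end{proof}

In Case I, condition \eqref{eq:lyap} is inherited from the Stokes model.

\begin{lem}\label{lem:lyap}
In Case I, let $S'$ be a compact neighbourhood of the points $g_i^0$. Let $\Lambda\in C^\infty(S^2)$ satisfy $\nabla\Lambda(g_i^0)=0$ and $\nabla\Lambda\cdot X_0\le-c\min_i|g-g_i^0|^2$ on $S'$. Then \eqref{eq:lyap} holds for small $\ep$, with functions $\Lambda_\ep$ that converge to $\Lambda$ uniformly.
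\end{lem}
\begin{proof}
Put $\Lambda_\ep(g)=\Lambda(g)-\sum_i\zeta_i(g)\,\nabla\Lambda(g_i)\cdot g$. Then $\Lambda_\ep\to\Lambda$ and $X_\ep\to X_0$ in $C^\infty$, and both $\nabla\Lambda_\ep$ and $X_\ep$ vanish at $g_i$. So $\nabla\Lambda_\ep\cdot X_\ep$ vanishes to second order at $g_i$. It converges in $C^2$ to $\nabla\Lambda\cdot X_0$, which has a negative definite Hessian at each $g_i^0$ and is negative elsewhere on $S'$. This gives \eqref{eq:lyap}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
The dynamics of \eqref{eq:ode} in this case is known from \cite{GGM}, and we include the short computation. Let $\lambda$ be the real eigenvalue of $\bC$, with unit eigenvector $g^0$. For $z=g-(g\cdot g^0)g^0$,
\[
g^0\cdot X_0(g)=g^0\cdot\big(z\times(\bC-\lambda)z\big).
\]
If this quadratic form vanished at some $z\ne0$, the plane spanned by $g^0$ and $z$ would be invariant under $\bC$, and all eigenvalues would be real. So the form is definite, and we choose the sign of $g^0$ to make it positive.

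It follows that $\pm g^0$ are nondegenerate zeros of $X_0$, and that $\Lambda=-g^0\cdot g$ satisfies the hypothesis of Lemma \ref{lem:lyap} with $S'=S^2$. Proposition \ref{prop:main} then applies to every weak solution, with $R$ and $\ep_0$ independent of the data. \qed

\subsection{Proof of Theorem \ref{thm:B}}
We use Case I with the single point $g^0$. Let $\phi_s$ be the flow of \eqref{eq:ode}. On the basin of $g^0$ put
\[
\Lambda(g)=\int_0^\infty|\phi_s(g)-g^0|^2\,ds .
\]
The map $\phi_s-g^0$ and its derivatives decay exponentially, locally uniformly. So $\Lambda$ is smooth, $\nabla\Lambda(g^0)=0$ and $\nabla\Lambda\cdot X_0=-|g-g^0|^2$. By Fatou's lemma, $\Lambda\to\infty$ at the boundary of the basin.

Let $l=\max_S\Lambda$ and $S'=\{\Lambda\le l+1\}$. We modify $\Lambda$ away from the compact set $S'$ to make it smooth on $S^2$, and apply Lemma \ref{lem:lyap}. As long as $g$ stays in $S'$, \eqref{eq:main} gives
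\[
\Lambda(g(T))\le l+o(1)+\vartheta^{-1}(c_*+C\eta^2)\le l+\tfrac12 ,
\]
provided that $c_*$, $\eta$ and then $\ep$ are small. So $g$ never leaves $S'$, and Proposition \ref{prop:main} applies. \qed

\subsection{Proof of Theorem \ref{thm:C}}
We use Case II, in which $\omega_{N(g)}=\bM\ell(g)$. Let
\[
\Lambda_\ep=\Lambda=-\tfrac12\operatorname{sgn}(\gamma)(g\cdot e_3)^2 .
\]
Then $|\nabla\Lambda|=d$, and \eqref{eq:torque} gives $\nabla\Lambda\cdot X_\ep=-(|\gamma|+o(1))\,d^2$. So \eqref{eq:lyap} holds on $S'=S^2$. By Proposition \ref{prop:main}, $u$ approaches $U_{g(t)}$ and $d(g(t))\to0$. Since $g$ is continuous, $|g(t)\cdot e_3|$ tends to $0$ or to $1$. This is the first assertion.

For the second, let $T\to\infty$ in \eqref{eq:main} through integer multiples of $1/\ep$, so that $\ep_T=\ep^2$. We get
\[
\lim_{t\to\infty}\Lambda(g(t))\le\Lambda(g_0)+\vartheta^{-1}(c_*+C\eta^2)<\max_{S^2}\Lambda ,
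\]
if $c_*$ and $\eta$ are small depending on $s$. The limit is the maximum or the minimum of $\Lambda$, so it is the minimum. This is the stated orientation.

For the ball, $\ell=0$ and $d=0$, and Proposition \ref{prop:main} applies with $\Lambda_\ep=0$. \qed

\appendix
\section{The relative energy inequality}\label{sec:app}
The following lemma is the usual weak--strong computation, adapted to \eqref{eq:sys}. It uses the energy inequality only from the initial time.

\begin{lem}\label{lem:rel}
Let $(u,g)$ be a weak solution. Let $a\in W^{1,\infty}(0,T;\CH)$ satisfy $(1+|x|)(|a|+|\nabla a|)\in L_\infty(0,T;L_2)$, and define $\CR$ by \eqref{eq:R}. Then $v=u-a$ satisfies
\[
\frac12\|v(T)\|_\rho^2+\int_0^T\big(1-C\|a\|_3\big)\|\nabla v\|_2^2\,dt
\le\frac12\|v(0)\|_\rho^2-\int_0^T\langle\CR,v\rangle\,dt .
\]
\end{lem}
\begin{proof}
We have
\[
|\fb(u;u,\varphi)|\le C\|u\|_{H^1}^2\big(\|\nabla\varphi\|_2+\|(1+|x|)\varphi\|_2\big).
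\]
By truncation in space and regularization in time, $a$ is therefore an admissible test field in \eqref{eq:weak}:
\[
(\rho u,a)\Big|_0^T=\int_0^T\big((\rho u,\pd_ta)-(\nabla u,\nabla a)-\fb(u;u,a)+\ep g\cdot\xi_a\big)\,dt .
\]
The field $\rho(u-r_u)=u-r_u$ is solenoidal. Integrating by parts with radial cut-offs gives $\fb(u;a,a)=0$ and $\fb(u;u,a)=-\fb(u;a,v)$. We subtract the identity above from \eqref{eq:energy}, and add $\frac12\|a\|_\rho^2\big|_0^T=\int_0^T(\rho a,\pd_ta)\,dt$. This yields
\[
\frac12\|v\|_\rho^2\Big|_0^T+\int_0^T\|\nabla v\|_2^2\,dt
\le-\int_0^T\big(\langle\CR,v\rangle+(\rho\,v\cdot\nabla a,v)\big)\,dt .
\]
In $\CB$ the matrix $\nabla a$ is antisymmetric, so $(v\cdot\nabla a)\cdot v=0$ there. Hence
\[
|(\rho\,v\cdot\nabla a,v)|=|(v\cdot\nabla v,a)|\le C\|a\|_3\|\nabla v\|_2^2 .\qedhere
\]
\end{proof}

\end{document}
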